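\documentclass[12pt]{amsart}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{convention}{Convention}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\title[Stability of the isoparametric classification]{The stability threshold
for the classification of isoparametric hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isoparametric hypersurface in the unit sphere of $\R^{N}$ is a level set of
a homogeneous polynomial whose gradient has constant length on the sphere. The
classification of these hypersurfaces rests on exact identities, and it does
not tell what happens in high dimensions when the length is constant only up
to a factor $1+\delta$.

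We answer this question for polynomials with connected zero set. For $\delta$
below an absolute constant, the degree is $1,2,3,4$ or $6$, and the polynomial
is close to a Cartan-M\"{u}nzner polynomial or to the quartic of an almost
Clifford system. For $\delta\leq c/\log N$, the zero set is isotopic to an
isoparametric hypersurface. The order $1/\log N$ is optimal: the
Rarita-Schwinger symbol produces hypersurfaces whose principal curvatures are
within $O(1/\log N)$ of four constants, and which are not homotopy equivalent
to any isoparametric hypersurface.
\end{abstract}

\keywords{isoparametric hypersurface, Clifford system, stability}
\subjclass{Primary 53C40}
\maketitle

\section{Introduction}

In~\cite{Mu}, M\"{u}nzner showed that an isoparametric hypersurface in
$S^{n+1}\subset\R^{N}$, $N=n+2$, with $g$ principal curvatures is a level set
of a form (homogeneous polynomial) $F$ of degree $g$, the Cartan-M\"{u}nzner
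polynomial, and that $g$ is $1,2,3,4$ or $6$. The classification is now
complete. It is due to Cartan for $g\leq 3$, to Dorfmeister, Neher and
Miyaoka~\cite{DN},~\cite{Mi} for $g=6$, and to Cecil, Chi and Jensen~\cite{CCJ}
and Chi (see~\cite{C2}) for $g=4$. Apart from two homogeneous examples, the
quartics are, up to sign, those of Ferus, Karcher and M\"{u}nzner~\cite{FKM},
\begin{equation}\label{FP}
F_{P}(x)=|x|^{4}-2\sum_{i=0}^{m}\ip{P_{i}x}{x}^{2},
\end{equation}
where the symmetric matrices $P_{i}$ form a Clifford system. That is,
$P(v):=\sum v_{i}P_{i}$ satisfies $P(v)^{2}=I$ for every unit vector $v$.

In~\cite{CCJ}, and more conceptually in~\cite{C1}, the sphere of involutions
$P(v)$ is recovered from exact identities for the second fundamental form of a
focal submanifold, which are in turn established by commutative algebra. It is
natural to ask whether the resulting rigidity survives when the hypothesis
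holds only approximately. In any one dimension it does, by compactness. Since
the quartics occur in unbounded dimensions, the real question is how the
admissible error depends on $N$.

We measure the error as follows. Call a form $F$ of degree $g\geq 1$ on
$\R^{N}$, $N\geq 3$, a {\em $\delta$-Cartan-M\"{u}nzner polynomial} if
$M:=F^{-1}(0)\cap S^{n+1}$ is nonempty and connected, and the Euclidean
gradient $DF$ satisfies
\begin{equation}\label{eik}
\left|\,g^{-2}|DF|^{2}-1\right|\leq\delta\quad\mbox{on }S^{n+1}.
\end{equation}
Nothing is assumed about the Laplacian. For $\delta=0$ these are exactly the
Cartan-M\"{u}nzner polynomials (compare~\cite{Mi2}, or see
Corollary~\ref{exact} below). Connectedness serves to discard the compositions
with Chebyshev polynomials, which solve the exact equation in every
degree~\cite{Tk}.

We prove three theorems. The first says that M\"{u}nzner's restrictions
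persist with an {\em absolute} tolerance. There is a $\delta_{0}>0$, independent
of both the degree and the dimension, such that $\delta\leq\delta_{0}$ forces
$g\in\{1,2,3,4,6\}$. The principal curvatures of $M$ are then within
$O(\delta)$ of M\"{u}nzner's values, with alternating multiplicities
(Theorem~\ref{T1}).

The second says that the classification itself has no absolute tolerance. For
infinitely many $N$ there is a quartic with $\delta\leq 8/\log N$ whose zero
set is not homotopy equivalent to any isoparametric hypersurface
(Theorem~\ref{T2}). Its principal curvatures tend uniformly to
$\pm1\pm\sqrt{2}$ as $N\to\infty$. So no pinching of the principal curvatures
that is independent of the dimension can force a closed embedded hypersurface
to have the homotopy type of an isoparametric one.

The third says that these examples show both the only way in which stability
can fail and the exact scale at which it does. With an absolute tolerance, $F$
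is close to a Cartan-M\"{u}nzner polynomial or to a quartic $\pm F_{P}$ in
which all the $P(v)$ are nearly involutions. With tolerance $c/\log N$, $F$ is
close to a Cartan-M\"{u}nzner polynomial, and $M$ is isotopic to an
isoparametric hypersurface (Theorem~\ref{T3}). Theorems~\ref{T1} and~\ref{T3}
concern polynomials satisfying~\eqref{eik}; we do not claim their analogues
for arbitrary smooth hypersurfaces with pinched principal curvatures.

The proof runs as follows. We first build substitutes for the focal
submanifolds, to which the topological theorems of M\"{u}nzner, Grove-Halperin
and Stolz apply. For $g=4$, one of the multiplicities is then $O(\log N)$. The
main step is to regard the quartic as a self-adjoint operator on symmetric
matrices. We show that this operator is nearly a projection, and that the
corresponding subspace is nearly a Clifford system. This uses neither the
classification nor commutative algebra. The system has $O(\log N)$ generators,
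and correcting them one at a time accounts for the logarithm.

Several ideas are borrowed. Solomon~\cite{So} studied exact isoparametric
quartics through the quadratic forms vanishing on a focal submanifold. The
correction in Lemma~\ref{round} adapts the block diagonalization of Chao,
Reichardt, Sutherland and Vidick~\cite{CRSV}. The use of the $J$-homomorphism
to tell Clifford examples apart is due to Wang~\cite{Wa}; see also~\cite{QTY}.
The matrices of Lemma~\ref{RS} are the symbol of the classical operator
of~\cite{RaS}.

\section{Preliminaries}

\begin{convention}
The letter $C$ and the symbol $O(\cdot)$ involve only absolute constants,
independent of $N,g$ and $\delta$. Matrices and tensors are measured in the
operator norm $\|\cdot\|$ unless stated otherwise. For a form, $\|F\|$ is the
maximum of $|F|$ on the unit sphere.
\end{convention}

\subsection{Bounded forms}
Kellogg's inequality~\cite{Ke} states that a form $E$ of degree $d$ satisfies
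$|DE|\leq d\|E\|$ on the unit sphere. Applying it to successive directional
derivatives, we have there
\begin{equation}\label{kel}
\|D^{j}E\|\leq d^{j}\|E\|.
\end{equation}

\begin{lemma}\label{isot}
If $F$ satisfies~\eqref{eik} with $\delta\leq 1/2$, and $F'$ is a form of the
same degree with $\|F-F'\|\leq 1/2$, then their zero sets in $S^{n+1}$ are
smooth and isotopic.
\end{lemma}

\noindent {\em Proof}. By~\eqref{kel}, every form on the segment from $F$ to
$F'$ has gradient of length at least $g(1/\sqrt{2}-1/2)>0$ on the sphere. At a
zero of the form the gradient is tangent to the sphere. $\Box$

\subsection{Disk bundle decompositions of the sphere}\label{top}
Suppose $S^{n+1}$ is the union, along their common boundary, of the normal disk
bundles of two closed connected submanifolds of codimensions $m_{1}+1$ and
$m_{2}+1$, where $1\leq m_{1}\leq m_{2}$. The following facts are due to
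M\"{u}nzner~\cite{Mu}, Grove and Halperin~\cite{GH} and Stolz~\cite{St}. They
are stated in this purely topological form in~\cite[Theorems A and 1.3]{Fa}.

The number $g':=2n/(m_{1}+m_{2})$ is $1,2,3,4$ or $6$. If $g'=3$ or $6$, then
$n\leq 24$. If $g'=4$, then either $(m_{1},m_{2})$ is $(2,2)$ or $(4,5)$, or
$m_{1}+m_{2}+1$ is divisible by $2^{\phi(m_{1}-1)}$, where $\phi(j)$ counts the
integers $1\leq s\leq j$ congruent to $0,1,2,4$ modulo $8$. Of the last
statement we only need the consequence $m_{1}\leq C\log N$.

\subsection{Almost Clifford systems}

\begin{definition}
An $\epsilon$-Clifford system with $K$ generators is a linear map $P$ from
$\R^{K}$ to the symmetric $N\times N$ matrices such that
$\|P(v)^{2}-I\|\leq\epsilon$ for all unit vectors $v$.
\end{definition}

Define $Y(x)\in\R^{K}$ by $\ip{Y(x)}{v}=\ip{P(v)x}{x}$, and put
$F_{P}=|x|^{4}-2|Y|^{2}$ as in~\eqref{FP}. Then $DF_{P}=4|x|^{2}x-8P(Y)x$, so
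that on the unit sphere
\begin{equation}\label{defect}
\frac{1}{16}|DF_{P}|^{2}-1=4\ip{(P(Y)^{2}-|Y|^{2}I)x}{x}.
\end{equation}
Thus $F_{P}$ satisfies~\eqref{eik} with $\delta=O(\epsilon)$ when
$\epsilon\leq1$. An exact system ($\epsilon=0$) makes $\R^{N}$ a Clifford
module, whence
\begin{equation}\label{dim}
N\geq 2^{(K-1)/2}.
\end{equation}

\begin{lemma}\label{round}
Let $P$ be an $\epsilon$-Clifford system with $K$ generators, where
$36K\epsilon\leq 1$. Then there is an exact system $P'$ with $K$ generators
such that $\|F_{P}-F_{P'}\|\leq 48K\epsilon$.
\end{lemma}

\noindent {\em Proof}. We modify $P$ in $K$ steps. Suppose that after $j$ steps
$P(e_{1}),\dots,P(e_{j})$ are anticommuting involutions, which anticommute with
$P(v)$ for $v$ in the span of $e_{j+1},\dots,e_{K}$, and that $P$ is
$\epsilon_{j}$-Clifford on this span, with $\epsilon_{j}\leq 2\epsilon$.

Replace $P(e_{j+1})$ by its sign $U$, which is within $\epsilon_{j}$ of it. For
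a unit vector $v$ in the span of $e_{j+2},\dots,e_{K}$, comparing the squares
of $P((v\pm e_{j+1})/\sqrt{2})$ shows that the anticommutator of $P(v)$ and
$P(e_{j+1})$ has norm at most $2\epsilon_{j}$. That of $P(v)$ and $U$ then has
norm at most $6\epsilon_{j}$. Write
$$
P^{\pm}(v)=\frac{1}{2}(P(v)\pm UP(v)U),
$$
so that $\|P^{+}(v)\|\leq 3\epsilon_{j}$, and replace $P(v)$ by $P^{-}(v)$. It
anticommutes with $U$, and both anticommute with the earlier generators. Since
$$
P^{-}(v)^{2}+P^{+}(v)^{2}=\frac{1}{2}(P(v)^{2}+UP(v)^{2}U),
$$
we may take $\epsilon_{j+1}=\epsilon_{j}+9\epsilon_{j}^{2}$, which is at most
$\epsilon+36(j+1)\epsilon^{2}\leq 2\epsilon$.

Each step moves $P(v)$ by at most $8\epsilon$ for any unit $v\in\R^{K}$. Hence
$|Y-Y'|\leq 8K\epsilon$ on the unit sphere, where $|Y|+|Y'|\leq 3$. $\Box$

\section{M\"{u}nzner's restrictions persist}

Let $F$ be a $\delta$-Cartan-M\"{u}nzner polynomial, with $\delta$ smaller than
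a suitable absolute constant. To make the estimates independent of the degree,
we work in this section on the sphere $\Sigma$ of radius $g$, with connection
$\nabla$. We set $f(x)=F(x/g)$ and identify $M$ with $\{f=0\}$. By Euler's
identity $\|F\|\leq 2$, and
\begin{equation}\label{sph}
|\nabla f|^{2}+f^{2}=1+E,
\end{equation}
where $E(gx)$ is the form $g^{-2}|DF(x)|^{2}-|x|^{2g-2}$. Since the principal
curvatures of $\Sigma$ are at most $1$, it follows from~\eqref{kel} that the
derivatives of order at most $3$ of $f$ and $E$ are $O(1)$ and $O(\delta)$,
respectively. Differentiating~\eqref{sph} gives
\begin{equation}\label{sph1}
(\nabla^{2}f+fI)\nabla f=\frac{1}{2}\nabla E.
\end{equation}

Let $\xi=\nabla f/|\nabla f|$. For $x\in M$, let $\gamma=\gamma_{x}$ be the
geodesic with $\gamma(0)=x$ and $\gamma'(0)=\xi$. Put
$$
R(x,t)=\nabla f(\gamma(t))-\cos t\;\gamma'(t)\in\R^{N},
$$
and let $d_{x}$ denote differentiation along $M$.

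\begin{lemma}\label{geod}
There is an absolute $\kappa\in(0,1]$ with the following property. Set
$\rho=\delta$ if $g\leq 7$, and $\rho=\delta^{\kappa}$ otherwise. Then
$f(\gamma(t))-\sin t$, $R$ and $d_{x}R$, together with their first
$t$-derivatives, are $O(\rho)$ for $|t|\leq 8\pi$.
\end{lemma}

\noindent {\em Proof}. Where $|f|\leq 0.9$, the field $\nabla_{\xi}\xi$ is,
by~\eqref{sph1}, the component of $\nabla E/(2|\nabla f|^{2})$ orthogonal to
$\xi$. So it is $O(\delta)$, and so is its derivative. The integral curve $c$
of $\xi$ from $x$ satisfies, in $\R^{N}$,
$$
c''=-c/g^{2}+\nabla_{\xi}\xi,\qquad f(c)'=|\nabla f|=\sqrt{1+E-f^{2}},
$$
while $\gamma''=-\gamma/g^{2}$ with the same initial data. By Gronwall's
inequality, $c-\gamma$, $c'-\gamma'$ and $f(c)-\sin t$ are $O(\delta)$ for
$|t|\leq 1$, together with their derivatives in $x$. As
$\nabla f(c)=|\nabla f|c'$, the three functions in the lemma are $O(\delta)$
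for $|t|\leq 1$.

Let $u(t)$ be a scalar component of one of them with respect to unit vectors.
It is a trigonometric polynomial in $t/g$ of degree at most $g+1$. For
$g\leq 7$ we are done, by the equivalence of norms in finite dimensions. In
general, $u$ is entire of exponential type at most $2$, and it is $O(1+|t|)$ on
the real axis. By the Phragm\'{e}n-Lindel\"{o}f principle it is $O(1)$ on the
complex disk $|t|\leq 10\pi$. The two-constants theorem, applied to this disk
slit along $[-1,1]$, gives $u=O(\delta^{\kappa})$ for $|t|\leq 9\pi$. Cauchy's
estimate takes care of $u'$. $\Box$

\vspace{3mm}

Let $A=-\nabla\xi$ be the shape operator of $M$ at $x$. Vectors $v\in T_{x}M$,
regarded as constant in $\R^{N}$, are parallel along $\gamma$, and
$d_{x}\gamma(t)=J(t)$, where
$$
J(t)=\cos(t/g)I-g\sin(t/g)A.
$$
The estimate for $d_{x}R$ therefore reads
\begin{equation}\label{jac}
\nabla^{2}f(\gamma(t))J(t)=\cos t\;J'(t)+O(\rho),
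\end{equation}
and this may be differentiated once in $t$. We call the zeros of $\det J$ the
focal times. Counted with multiplicity, there are $n$ of them in $(0,g\pi)$ and
$n$ in $(-g\pi,0)$. Put $t_{k}=(k-1/2)\pi$ for $-7\leq k\leq 8$.

\begin{lemma}\label{cluster}
Every focal time in $[-8\pi,8\pi]$ is within $O(\rho)$ of some $t_{k}$. Let
$V_{k}$ be spanned by the eigenvectors of $A$ with a focal time near $t_{k}$.
Then $(-1)^{k}\nabla^{2}f(\gamma(t_{k}))$ is within $O(\rho)$ of the orthogonal
projection onto $V_{k}\oplus\R\gamma'(t_{k})$.
\end{lemma}

\noindent {\em Proof}. On an eigenvector of $A$, $J$ acts by a scalar $j(t)$.
Since $j(0)=1$, $j'(0)=O(1)$ and $|j''|\leq|j|$, the quantity $j^{2}+j'^{2}$
lies between two positive absolute constants on $[-8\pi,8\pi]$. At a zero $s$
of $j$, then,~\eqref{jac} gives $\cos s=O(\rho)$. This is the first assertion.

On $V_{k}$ we have $J(t_{k})=O(\rho)$, and $J'(t_{k})$ has a bounded inverse.
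On the orthogonal complement of $V_{k}$ in $T_{x}M$, $J(t_{k})$ has a bounded
inverse, because a sufficiently small value of $j(t_{k})$ forces a zero of $j$
within distance $1$ of $t_{k}$. So~\eqref{jac} at $t_{k}$ gives
$\nabla^{2}f=O(\rho)$ on the complement, and its derivative gives
$\nabla^{2}f=-\sin t_{k}\,I+O(\rho)$ on $V_{k}$. The latter formula holds on
$\gamma'$ as well, by the estimate for $\partial R/\partial t$. $\Box$

\vspace{3mm}

The critical set of $f$ need not be a manifold. The next lemma supplies a
substitute.

\begin{lemma}\label{disk}
The regions $\{f\geq 0\}$ and $\{f\leq 0\}$ are diffeomorphic to the normal
disk bundles of closed connected submanifolds $X_{+}$ and $X_{-}$ of
codimensions $m_{\pm}+1\geq 2$. Moreover, $\dim V_{k}$ is $m_{+}$ for odd $k$
and $m_{-}$ for even $k$.
\end{lemma}

\noindent {\em Proof}. Fix a small absolute constant $\sigma$, let
$\delta\ll\sigma^{2}$, and set $\Omega=\{f\geq 1-\sigma^{2}\}$. On $\Omega$ we
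have $\nabla f=O(\sigma)$, and the derivative of~\eqref{sph1} shows that
$$
(\nabla^{2}f)^{2}+\nabla^{2}f=O(\sigma).
$$
Let $\Pi$ be the spectral projection of $\nabla^{2}f$ for the eigenvalues near
$-1$; the others are near $0$. Writing $\Pi$ as a contour integral of the
resolvent, we see that it is smooth with $\nabla\Pi=O(1)$. Hence the vector
field $Z:=\Pi\nabla f$ satisfies
$$
\nabla Z=-\Pi+O(\sigma),\qquad \nabla f-Z=O(\delta),
$$
the second by~\eqref{sph1}. The zero set $X_{+}$ of $Z$ thus lies in the
interior of $\Omega$. As a section of the image of $\Pi$, the field $Z$ is
transverse to zero. So $X_{+}$ is a closed submanifold whose codimension is the
rank of $\Pi$, and it is a nondegenerate manifold of minima of
$\psi:=|Z|^{2}$. Small sublevel sets of $\psi$ are therefore normal disk
bundles of $X_{+}$.

Now $Zf=\psi$ and $Z\psi\leq-\psi$. Hence every trajectory of $Z$ in
$\Omega\setminus X_{+}$ enters transversally through $\partial\Omega$, stays in
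$\Omega$, and crosses each small level of $\psi$ exactly once. So $\Omega$ is
such a disk bundle with a collar attached. The same is true of $\{f\geq 0\}$,
since by~\eqref{sph} $f$ has no critical value in $[0,1-\sigma^{2}]$.

Each component of $\{f\geq 0\}$ has nonempty boundary, and $M$ is connected. So
$X_{+}$ is connected and of positive codimension. The codimension is not $1$,
because closed hypersurfaces of a sphere are two-sided. For odd $k$ we have
$\gamma(t_{k})\in\Omega$, where $\Pi$ has rank $\dim V_{k}+1$ by
Lemma~\ref{cluster}. Finally, replace $f$ by $-f$. $\Box$

\begin{theorem}\label{T1}
There is an absolute constant $\delta_{0}>0$ such that every
$\delta$-Cartan-M\"{u}nzner polynomial with $\delta\leq\delta_{0}$ has degree
$g\in\{1,2,3,4,6\}$. At every point of $M\subset S^{n+1}$, the principal
curvatures form $g$ clusters, lying within $C\delta$ of
$$
\cot\frac{(2k-1)\pi}{2g},\qquad k=1,\dots,g.
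$$
Their multiplicities alternate between two positive integers $m_{+},m_{-}$ with
$2n=g(m_{+}+m_{-})$, which obey the restrictions of Section~\ref{top}.
\end{theorem}

\noindent {\em Proof}. By Lemma~\ref{disk} and Section~\ref{top},
$n\leq 3(m_{+}+m_{-})$. If $g\geq 8$, the interval $(0,g\pi)$ contains at least
$4(m_{+}+m_{-})$ focal times, which is too many. So $g\leq 7$ and
$\rho=\delta$. Counting the focal times in $(-g\pi,g\pi)$ now gives
$2n=g(m_{+}+m_{-})$, that is, $g=g'$. A focal time $s$ corresponds to the
principal curvature $\cot(s/g)$ in the unit sphere. $\Box$

\begin{corollary}\label{exact}
If $\delta=0$, then $M$ is isoparametric and $F$ is its Cartan-M\"{u}nzner
polynomial.
\end{corollary}

\noindent {\em Proof}. $M$ has $g$ constant principal curvatures. By
Lemma~\ref{geod}, $F=\cos g\theta$ along each normal circle, where $\theta$ is
the arc length from the first focal point. This is M\"{u}nzner's definition of
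the polynomial. $\Box$

\section{The quartic comes from an almost Clifford system}

We return to the unit sphere and assume $g=4$ and $\delta\leq\delta_{0}$.
Changing the sign of $F$ if necessary, we arrange that $m_{+}\leq m_{-}$, so
that $m_{+}\leq C\log N$. Set
$$
G=\frac{1}{2}(|x|^{4}-F),\qquad h(x)=\frac{1}{4}D^{2}G(x),\qquad
\eta=\delta+\sqrt{\frac{\log N}{N}}.
$$
Thus $h$ is a quadratic map into the space ${\mathcal S}$ of symmetric
matrices. Besides the operator norm, we use on ${\mathcal S}$ the Euclidean
norm
$$
|B|_{2}=\tau(B^{2})^{1/2}\leq\|B\|,\qquad\tau:=\frac{1}{N}{\rm tr},
$$
in which bounded matrices of rank $O(\log N)$ are $O(\eta)$.

\begin{lemma}\label{hess}
On the unit sphere,
$$
\tau(h)=O(\eta),\qquad|h|_{2}^{2}=G+O(\eta),\qquad
|dh(DG)-8h|_{2}=O(\eta).
$$
\end{lemma}

\noindent {\em Proof}. Every point lies on a great circle $\gamma$ normal to
$M$. Parametrize it by the arc length $\theta=t/4-\pi/8$. By Lemma~\ref{geod},
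\begin{equation}\label{DG}
G=\sin^{2}2\theta+O(\delta),\qquad
DG=4\sin^{2}2\theta\;\gamma+2\sin 4\theta\;\gamma'+O(\delta).
\end{equation}
The spaces $V_{2}$ and $V_{4}$ focus within $O(\delta)$ of $\theta_{2}=\pi/4$
and $\theta_{4}=3\pi/4$. For a vector $v$ tangent to the sphere, the Euclidean
and spherical Hessians are related by
$$
D^{2}G\,v=\nabla^{2}G\,v+4Gv+3\ip{DG}{v}\gamma.
$$
So for $|\theta|\leq\pi/8$ and a unit vector $v\in V_{k}$, $k=2,4$, we obtain
from~\eqref{jac}
$$
4hv=\left(2\sin 4\theta\cot(\theta-\theta_{k})+4\sin^{2}2\theta\right)v
+O(\delta).
$$
The coefficient is $-4\sin 2\theta$ for $k=2$ and $4\sin 2\theta$ for $k=4$.
Let $U$ be $-I$ on $V_{2}$, $I$ on $V_{4}$, and zero on their orthogonal
complement in $\R^{N}$, which has dimension $2m_{+}+2$. Since $\|h\|\leq C$,
$$
|h(\gamma(\theta))-\sin 2\theta\;U|_{2}=O(\eta).
$$
The matrix on the left is a trigonometric polynomial of degree $2$, so the
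estimate extends to all $\theta$ and to its $\theta$-derivative. The first two
assertions follow, as $\tau(U)=0$ and $\tau(U^{2})=1+O(\eta)$. For the third,
we use~\eqref{DG} and $dh(\gamma)=2h$. Up to $O(\eta)$ in $|\cdot|_{2}$,
$$
dh(DG)=(8\sin^{3}2\theta+4\sin 4\theta\cos 2\theta)U=8\sin 2\theta\;U.
\quad\Box
$$

\vspace{3mm}

We now view the quartic as a linear operator $\Phi$ on ${\mathcal S}$, defined
by
$$
\ip{\Phi(B)x}{x}=\tau(Bh(x)).
$$
It is self-adjoint for $|\cdot|_{2}$, by the symmetry of $D^{4}G$. It also
converts the weak norm into the strong one:
\begin{equation}\label{smooth}
\|\Phi(B)\|\leq C|B|_{2},\qquad\|\Phi(I)\|\leq C\eta,
\end{equation}
by the Cauchy-Schwarz inequality and Lemma~\ref{hess}, respectively. The next
lemma is the heart of the matter.

\begin{lemma}\label{key}
If $|B|_{2}\leq 1$ and $Q=\Phi(B)$, then
$$
\|\Phi(Q)-Q\|\leq C\eta,\qquad\|Q^{2}-|Q|_{2}^{2}I\|\leq C\eta.
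$$
\end{lemma}

\noindent {\em Proof}. Pairing the last estimate of Lemma~\ref{hess} with $B$,
we find that the quartic form
$$
\ip{Qx}{DG(x)}-4|x|^{2}\ip{Qx}{x}
$$
is $O(\eta)$ on the unit sphere. By~\eqref{kel} so is its Hessian, which is
four times
$$
Qh+hQ+dh(Qx)-2\ip{Qx}{x}I-2|x|^{2}Q-4(x\otimes Qx+Qx\otimes x).
$$
Multiply by a matrix $B'\in{\mathcal S}$ with $\|B'\|\leq C$ and apply $\tau$.
The last term contributes $O(1/N)$, and
$\tau(B'dh(Qx))=2\ip{\Phi(B')x}{Qx}$. The result is an estimate for a quadratic
form in $x$, which says that, in the operator norm,
\begin{multline}\label{master}
\Phi(B'Q+QB')+\Phi(B')Q+Q\Phi(B')\\
=2\tau(B')Q+2\tau(B'Q)I+O(\eta).
\end{multline}

Take $B'=I$. Since $\tau(Q)=\tau(B\Phi(I))=O(\eta)$, we get the first
assertion. By linearity it says that
\begin{equation}\label{proj}
\|\Phi^{2}(B)-\Phi(B)\|\leq C\eta|B|_{2}\quad\mbox{for all }B\in{\mathcal S}.
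\end{equation}
Next take $B'=Q$. With the first assertion,~\eqref{master} becomes
\begin{equation}\label{square}
\Phi(Q^{2})+Q^{2}=|Q|_{2}^{2}I+O(\eta).
\end{equation}
Apply $\Phi$ to this equation. By~\eqref{proj} the left side becomes
$2\Phi(Q^{2})+O(\eta)$, and by~\eqref{smooth} the right side becomes $O(\eta)$.
So $\Phi(Q^{2})=O(\eta)$, and~\eqref{square} is the second assertion. $\Box$

\begin{proposition}\label{quartic}
If $\eta$ is smaller than an absolute constant, there is a $C\eta$-Clifford
system $P$ with $\|F-F_{P}\|\leq C\eta$.
\end{proposition}

\noindent {\em Proof}. By~\eqref{proj}, each eigenvalue of $\Phi$ is within
$C\eta$ of $0$ or $1$. Let $W$ be the sum of the eigenspaces of the second
kind, with an orthonormal basis $P_{i}$ for $|\cdot|_{2}$. A unit vector of $W$
is $\Phi(B)$ for some $B$ with $|B|_{2}\leq 2$. By Lemma~\ref{key}, then,
$P(v)=\sum v_{i}P_{i}$ is a $C\eta$-Clifford system, and
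$$
\|\Phi(B)-B\|\leq C\eta|B|_{2}\quad\mbox{for }B\in W.
$$
For $B\perp W$ we have $|\Phi(B)|_{2}\leq C\eta|B|_{2}$, so that
by~\eqref{proj} and~\eqref{smooth}
$$
\|\Phi(B)\|\leq\|\Phi(\Phi(B))\|+C\eta|B|_{2}\leq C\eta|B|_{2}.
$$
By the definition of $\Phi$, these two estimates say that, for $|x|=1$,
$$
\Big|h(x)-\sum_{i}\ip{P_{i}x}{x}P_{i}\Big|_{2}\leq C\eta.
$$
Hence $G=|h|_{2}^{2}+O(\eta)=\sum_{i}\ip{P_{i}x}{x}^{2}+O(\eta)$. $\Box$

\section{The Rarita-Schwinger quartics}

In this section $m\geq 32$ is a power of $2$, and
$$
N=2l=m2^{m/2},\qquad k=l-m-1.
$$
We consider systems $P$ with $m+1$ generators on $\R^{N}$ such that
\begin{equation}\label{pinch}
3/4\leq|P(v)x|\leq 1
\end{equation}
for all unit vectors $v$ and $x$. Let $M_{P}$ and $X_{P}$ be the zero sets of
$F_{P}$ and $Y$ in $S^{N-1}$. The positive spectral subspaces of the $P(v)$
form a vector bundle $\zeta_{P}$ over $S^{m}$, of rank $l$ because
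$P(-v)=-P(v)$. Let $q(P)$ be its class in $\widetilde{KO}(S^{m})\cong\Z$.

An irreducible exact system with $m+1$ generators acts on a space of dimension
$2^{m/2}$, and its bundle is a generator of this group~\cite{ABS},~\cite{FKM}.
An exact system $P'$ on $\R^{N}$ is a sum of $m$ irreducible ones, so that
\begin{equation}\label{bound}
|q(P')|\leq m.
\end{equation}

\begin{lemma}\label{RS}
There is a $(4/m)$-Clifford system $P$ satisfying~\eqref{pinch} with
$q(P)=m+2$.
\end{lemma}

\noindent {\em Proof}. Let $c(v)=\sum_{i=0}^{m}v_{i}c_{i}$ be an irreducible
exact system on a space $S$, with class $1$. Then $\Gamma(v)=c(v)\otimes I$ is
an exact system on $S\otimes\R^{m+1}$, with class $m+1$. Embed $S$
isometrically by
$$
\iota(s)=\frac{1}{\sqrt{m+1}}\sum_{i=0}^{m}c_{i}s\otimes e_{i}.
$$
The orthogonal complement of $\iota(S)$ has dimension $N$. Let $P(v)$ be the
compression of $\Gamma(v)$ to it. Since $\sum_{i}c_{i}c(v)c_{i}=(1-m)c(v)$,
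we have the block form
$$
\Gamma(v)=\left(\begin{array}{cc}-a\,c(v)&b^{*}\\ b&P(v)\end{array}\right),
\qquad a=\frac{m-1}{m+1}.
$$
For $|v|=1$, the identity $\Gamma(v)^{2}=I$ gives $b^{*}b=(1-a^{2})I$ and
$P(v)^{2}=I-bb^{*}$. So $a^{2}I\leq P(v)^{2}\leq I$, where $1-a^{2}<4/m$. As
$\|b\|<1$, the off-diagonal blocks can be shrunk to zero through invertible
matrices. The class of $-c$ is $-1$, and so $m+1=-1+q(P)$. $\Box$

\begin{lemma}\label{inv}
If $P$ satisfies~\eqref{pinch}, then $M_{P}$ has the integral homology of
$S^{m}\times S^{k}\times S^{k+m}$. If $P'$ also satisfies~\eqref{pinch}, and
$M_{P}$ and $M_{P'}$ are homotopy equivalent, then
$q(P)\equiv\pm q(P')$ modulo $6m$.
\end{lemma}

\noindent {\em Proof}. Consider the set of $(v,x)\in S^{m}\times S^{N-1}$ with
$\ip{P(v)x}{x}>0$. It fibers over $S^{N-1}\setminus X_{P}$ with open
hemispheres as fibers. By shrinking the negative spectral component of $x$, it
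also deformation retracts to the sphere bundle $S(\zeta_{P})$. Hence
$$
S^{N-1}\setminus X_{P}\simeq S(\zeta_{P}).
$$
Since $l>m$, this sphere bundle has a section, and collapsing the section gives
a Thom space. So $S(\zeta_{P})$ is stably equivalent to
\begin{equation}\label{cells}
S^{m}\vee(S^{l-1}\cup_{\alpha}e^{l+m-1}),
\end{equation}
where $\alpha$ is, up to sign, the image of $q(P)$ under the stable
$J$-homomorphism~\cite[\S 10]{Ad}.

The spherical gradient of $\ip{P(v)x}{x}$ is $2(P(v)x-\ip{P(v)x}{x}x)$.
By~\eqref{pinch}, $Y$ is therefore a proper submersion over the open ball of
radius $3/4$. Thus $X_{P}$ is a closed orientable manifold of dimension $2k+m$,
and
$$
M_{P}=\{|Y|^{2}=1/2\}\cong X_{P}\times S^{m}.
$$
By Alexander and Poincar\'{e} duality, $H^{*}(X_{P};\Z)$ has a basis $1,y,z,yz$
with $\deg y=k$ and $\deg z=k+m$. This proves the first assertion.

Let $u$ generate $H^{m}(S^{m})$. As $k>m$, a homotopy equivalence
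$M_{P}\to M_{P'}$ pulls back $u'$ to $\pm u$ and $y'$ to $\pm y$, and hence
$z'$ to $\pm z$ plus a multiple of $uy$. The composition
$$
X_{P}\longrightarrow M_{P}\longrightarrow M_{P'}\longrightarrow X_{P'}
$$
is then an isomorphism in cohomology, and so a stable equivalence. By
Spanier-Whitehead duality the complements are stably equivalent too. Composing
with the inclusion and the projection in~\eqref{cells}, we get a stable map of
the two-cell complexes that has degree $\pm1$ on each cell. Hence
$\alpha=\pm\alpha'$.

The order of the image of $J$ in the $(m-1)$-stem is divisible by the
denominator of $B_{m/2}/m$~\cite{Ad}, where $B_{2}=1/6,B_{4}=-1/30,\dots$ are
the Bernoulli numbers. By von Staudt's theorem the denominator of $B_{m/2}$ is
divisible by $6$. As $m$ is a power of $2$, the order is divisible by $6m$.
$\Box$

\begin{theorem}\label{T2}
Let $m\geq 32$ be a power of $2$ and $N=m2^{m/2}$. There is a
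$\delta$-Cartan-M\"{u}nzner quartic on $\R^{N}$ with $\delta\leq 8/\log N$,
whose zero set $M$ is not homotopy equivalent to any closed isoparametric
hypersurface in a sphere. For large $m$, the principal curvatures of $M$ are
everywhere within $C/\log N$ of $\pm1\pm\sqrt{2}$.
\end{theorem}

\noindent {\em Proof}. Take $F_{P}$ with $P$ as in Lemma~\ref{RS}. Its zero set
is connected by Lemma~\ref{inv}. By~\eqref{defect}, it satisfies~\eqref{eik}
with $\delta=16/m\leq 8/\log N$. The last assertion follows from
Theorem~\ref{T1}.

Suppose $M_{P}$ is homotopy equivalent to an isoparametric hypersurface $M'$.
By~\cite{Mu}, the mod $2$ Betti numbers of $M'$ add up to $2g$, so $g=4$, and
its mod $2$ Poincar\'{e} polynomial is
$(1+t^{m_{1}})(1+t^{m_{2}})(1+t^{m_{1}+m_{2}})$. So its multiplicities are
$(m,k)$, and $M'\subset S^{N-1}$. By~\cite{CCJ}, an isoparametric hypersurface
with $g=4$ and $m_{2}\geq 2m_{1}-1$ is a level set of $F_{P'}$ for an exact
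system $P'$. This system has $m+1$ or $k+1$ generators, and the latter is
excluded by~\eqref{dim}. Thus $M'\cong M_{P'}$ with $P'$ as in~\eqref{bound}.
By Lemma~\ref{inv}, $6m$ divides one of the numbers $m+2\pm q(P')$. Both lie
between $2$ and $2m+2$, a contradiction. $\Box$

\section{The concluding argument}

\begin{theorem}\label{T3}
For every $\epsilon>0$ there is a $c>0$ such that the following hold for every
$\delta$-Cartan-M\"{u}nzner polynomial $F$, of any degree and in any number $N$
of variables.

{\rm (a)} If $\delta\leq c$, then $F$ is within $\epsilon$ of a
Cartan-M\"{u}nzner polynomial, or of $\pm F_{P}$ for an $\epsilon$-Clifford
system $P$.

{\rm (b)} If $\delta\leq c/\log N$, then $F$ is within $\epsilon$ of a
Cartan-M\"{u}nzner polynomial, and $M$ is isotopic to an isoparametric
hypersurface.

\noindent Statement {\rm (b)} is false with $8/\log N$ in place of $c/\log N$,
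for infinitely many $N$.
\end{theorem}

\noindent {\em Proof}. We may assume $\epsilon\leq 1/2$ and
$c\leq\min(\delta_{0},1/2)$. Call a form {\em exact} if it
satisfies~\eqref{eik} with $\delta=0$. An exact form of degree $g$ within
$\epsilon$ of $F$ has zero set isotopic to $M$ by Lemma~\ref{isot}, and so it
is a Cartan-M\"{u}nzner polynomial by Corollary~\ref{exact}.

Let $N_{0}\geq 26$ be large, depending on $\epsilon$. By Theorem~\ref{T1},
$g\leq 6$. For $N\leq N_{0}$, a sequence of polynomials with $\delta\to 0$
subconverges to an exact form. So both statements hold in these dimensions if
$c$ is small.

Let $N>N_{0}$, so that $g=1,2$ or $4$. If $g=1$, rescale $F$. If $g=2$, then
$F=\ip{Bx}{x}$ with $\|B^{2}-I\|\leq\delta$, and we replace $B$ by its sign. If
$g=4$, Proposition~\ref{quartic} provides a $C\eta$-Clifford system $P$ with
$\|F\mp F_{P}\|\leq C\eta$. This proves (a), since $\eta$ is as small as we
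please when $c$ is small and $N_{0}$ is large.

Under the hypothesis of (b), even
$$
\eta\log N\leq c+\frac{(\log N)^{3/2}}{\sqrt{N}}
$$
is as small as we please. Put $K=\lfloor 2\log_{2}N\rfloor+3$. If $P$ had $K$
or more generators, Lemma~\ref{round} applied to $K$ of them would produce an
exact system violating~\eqref{dim}. So $P$ has fewer than $K$ generators.
Lemma~\ref{round} now applies to $P$ itself, and gives an exact system $P'$
with
$$
\|F\mp F_{P'}\|\leq C\eta\log N\leq\epsilon.
$$
By~\eqref{defect}, $F_{P'}$ is exact, which proves (b). The last assertion is
Theorem~\ref{T2}. $\Box$

\end{document}
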